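\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Alb}{{\rm Alb}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\dv}{{\rm div}}
\newcommand{\reg}{{\rm reg}}
\newcommand{\wt}{\widetilde}

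\begin{document}
\title[Leading factors of endomorphisms]{Leading factors of endomorphisms and the Kawaguchi-Silverman conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a surjective endomorphism of a projective variety over $\Qb$, of any dimension and with any singularities. We prove the Kawaguchi-Silverman conjecture for $f$ whenever the first dynamical degree $\la_1(f)$ is not an algebraic unit, and whenever no cohomological Lyapunov exponent of $f$ is less than $1$. More generally, we show that the conjecture for all surjective endomorphisms is equivalent to its special case for automorphisms.

These results follow from a structure theorem. Assume that $f$ has a Zariski dense orbit and that $\la_1(f)>1$. Then, up to an iterate and a finite cover, $f$ has a factor with the same first dynamical degree which is a polarized endomorphism, an endomorphism of an abelian variety, or an automorphism. The proof does not use the minimal model program.
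\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective variety of dimension $d\geq 1$ over $\Qb$ or $\C$, and let $f:X\to X$ be a surjective endomorphism. Its first dynamical degree $\la_1(f)$ is the spectral radius of $f^*$ on $N^1(X)_\R$. This paper determines where this eigenvalue comes from when $f$ is not invertible, and applies the answer to the growth of heights along orbits.

\subsection{Arithmetic degrees}
Assume that the base field is $\Qb$, and let $h\geq 1$ be a Weil height of an ample divisor. For $x\in X(\Qb)$, the \emph{arithmetic degree}
$$\alpha_f(x):=\lim_{n\to\infty}h(f^n(x))^{1/n}$$
exists and lies in $[1,\la_1(f)]$ by \cite{KS16b}. Here is the conjecture of Kawaguchi and Silverman \cite{KS16a} in the case of endomorphisms.

\begin{con}[KSC]
If the orbit of $x$ is Zariski dense, then $\alpha_f(x)=\la_1(f)$.
\end{con}

It is known for polarized endomorphisms \cite{CS93}, abelian varieties \cite{KS16b,Sil17}, surfaces \cite{Kaw08,MSS18,MZ22} and hyper-K\"ahler manifolds \cite{LS21}. Following \cite{MZ22,MY22}, Meng and Zhong proved it on $\Q$-factorial klt varieties admitting an int-amplified endomorphism \cite{MZg24}. Meng and Zhang proved it for non-invertible endomorphisms of smooth threefolds \cite{MZ23}. These last results rest on the equivariant minimal model program, which accounts for their assumptions on the dimension and the singularities.

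\subsection{Cohomological Lyapunov exponents}
Let $\la_0(f),\dots,\la_d(f)$ be the dynamical degrees, and set $\mu_i(f):=\la_i(f)/\la_{i-1}(f)$. We have $\la_1(f)=\mu_1(f)\geq\dots\geq\mu_d(f)$, and the product of the $\mu_i(f)$ is $\deg f$. Xie \cite{Xie25} identified these exponents with the spectrum of $f^*$ for the big cone, and named KSC as an intended application. Using his theorem, Song, Xie and Yang \cite[Theorem 1.1]{SXY25} proved that $\alpha_f(x)$ is one of the $\mu_i(f)$ when the orbit of $x$ is dense. So KSC holds if no exponent lies in $[1,\mu_1(f))$, and the problem is to exclude the exponents in this interval. We do it by passing to a factor.

\subsection{Leading factors}
A \emph{system} $(X,f)$ is a normal projective variety of positive dimension with a surjective endomorphism. Such an endomorphism is finite. It is \emph{polarized} if $f^*H\equiv qH$ for an ample divisor $H$ and an integer $q\geq 2$.

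\begin{defi}
A \emph{cover} of $(X,f)$ is a system $(X',f')$ with an equivariant finite surjective morphism $X'\to X$. A \emph{factor} of $(X,f)$ is a system $(Y,g)$ with an equivariant dominant rational map $X\dashrightarrow Y$. The factor is \emph{leading} if $\la_1(g)=\la_1(f)$.
\end{defi}

A cover has the same exponents as $f$. By the product formula \cite{DN11,Dan20}, the exponents of a factor form a sub-multiset of those of $f$. In particular $\la_1(g)\leq\la_1(f)$.

\subsection{Main results}
The geometric result is the following.

\begin{thm}\label{thmfactorintro}
Let $(X,f)$ be a system over $\C$ or $\Qb$ with a Zariski dense orbit and with $\la_1(f)>1$. Then, for some $m\geq 1$, a cover of $(X,f^m)$ has a leading factor $(Y,g)$ of one of the following types:
\begin{itemize}
\item[(a)] $g$ is polarized;
\item[(b)] $Y$ is an abelian variety;
\item[(c)] $g$ is an automorphism.
\end{itemize}
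If $\deg f>1$, we can arrange that $\dim Y<\dim X$ in case {\rm (c)}.
\end{thm}

Nakayama and Zhang \cite{NZ09,NZ10} began the decomposition of endomorphisms into such blocks. They treated \'etale and polarized endomorphisms, in part under conjectures of the minimal model program. Theorem \ref{thmfactorintro} describes only the block which carries $\la_1(f)$, but it is unconditional and allows any ramification and any singularities.

\medskip

The proof has three steps. First, bend-and-break and the finite generation of divisor class groups show that an iterate of $f$ is polarized, or $f$ has a leading factor of smaller dimension, or $f$ is ramified only along a totally invariant divisor. In the last case $f$ induces a self-embedding of the fundamental group of an open subset of $X$. Second, we find central elements which are contracted by this self-embedding. They give deck transformations of the iterates of $f$, and these generate a positive-dimensional algebraic group. Third, we use the action of this group to produce a leading factor.

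The second step uses theorems of Reid \cite{Rei14} and Gl\"ockner-Willis \cite{GW10} on contraction groups, and a theorem of Cadorel-Deng-Yamanoi \cite{CDY22} on special varieties. The idea of studying self-covers through contraction groups and their deck groups is due to van Limbeek \cite{vL16,vL17}, who worked under normality assumptions on the covers. Here these assumptions are replaced by the existence of a dense orbit.

\medskip

Theorem \ref{thmfactorintro} has the following consequence for heights.

\begin{thm}\label{thmkscintro}
Let $f$ be a surjective endomorphism of a projective variety of dimension $d$ over $\Qb$.
\begin{itemize}
\item[(i)] If $\la_1(f)$ is not an algebraic unit, for example if it is an integer $\geq2$, then KSC holds for $f$.
\item[(ii)] If $\deg f>1$ and KSC holds for automorphisms of smooth projective varieties of dimension $<d$, then KSC holds for $f$.
\end{itemize}
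In particular, KSC for all surjective endomorphisms is equivalent to KSC for automorphisms of smooth projective varieties.
\end{thm}

\begin{cor}\label{corkscintro}
KSC holds for $f$ in each of the following cases:
\begin{itemize}
\item[(i)] $\mu_d(f)\geq 1$, for example when $f$ is int-amplified;
\item[(ii)] $d=3$ and $\deg f>1$;
\item[(iii)] there is no $I\subseteq\{1,\dots,d\}$ such that $1\in I$, $\prod_{i\in I}\mu_i(f)=1$, and $1\leq \mu_j(f)<\mu_1(f)$ for some $j\in I$.
\end{itemize}
\end{cor}

\subsubsection{Automorphisms}
We do not prove KSC in full. An automorphism has no ramification and no deck transformations, so our method says nothing new about it. By Theorem \ref{thmkscintro}, this is the only case that remains.

\section{Factors and nef eigenclasses}
Until the end of Section \ref{secgroup} we work over $\C$. We fix a system $(X,f)$ of dimension $d$ and a very ample divisor $H$ on $X$, and we set $\la:=\la_1(f)$. The existence of a Zariski dense orbit passes to iterates, covers and factors.

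\subsection{Fibrations}
A factor $(Y,g)$ is a \emph{fibration} if $\C(Y)$ is algebraically closed in $\C(X)$. A leading fibration with $\dim Y<d$ is called a \emph{reduction} of $(X,f)$. The descent to the Chow variety in the next lemma goes back to Nakayama \cite{Nak10}.

\begin{lem}\label{lemchow}
Let $F$ be a field with $\C\subsetneq F\subseteq\C(X)$. Assume that $F$ is algebraically closed in $\C(X)$ and that $f^*F\subseteq F$. Then $F$ is the function field of a fibration $\pi:(X,f)\dashrightarrow (Y,g)$. Moreover, we can choose $Y$ so that the normalization $\wt X$ of the graph of $\pi$ is equidimensional over $Y$, and the endomorphism $\wt f$ of $\wt X$ induced by $(f,g)$ maps each fiber of $\wt X\to Y$ onto a fiber.
\end{lem}

\begin{proof}
The field $F$ defines a rational map from $X$ with irreducible general fibers. Let $Y$ be the normalization of the subvariety of the Chow variety of $X$ which is the closure of the family of these fibers. Write $Z_y$ for the cycle attached to $y\in Y$. Then $\C(Y)=F$, and $f$ induces a dominant rational self-map $g$ of $Y$.

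Since $f$ is finite, there is $\delta\geq1$ such that $f_*Z_y=\delta Z_{g(y)}$ for general $y$. Push-forward of cycles commutes with specialization, so $f_*Z_y=\delta Z_{y'}$ for every point $(y,y')$ of the closed graph of $g$. Hence this graph is finite and birational over $Y$. By Zariski's main theorem, $g$ is a morphism.

The fiber of $\wt X$ over $y$ maps finitely to the support of $Z_y$. So $\wt X\to Y$ is equidimensional, and it is universally open because $Y$ is normal. Hence $\wt X\times_{Y,g}Y$ is irreducible. The finite morphism $\wt X\to\wt X\times_{Y,g}Y$ defined by $\wt f$ is therefore surjective, which is the last assertion.
\end{proof}

\begin{lem}\label{lembasechange}
Let $(Y,g)$ be a fibration of $(X,f)$, and let $(Y',g')$ be a cover of $(Y,g)$. Then $(Y',g')$ is a factor of a cover of $(X,f)$.
\end{lem}

\begin{proof}
The ring $\C(X)\otimes_{\C(Y)}\C(Y')$ is a field, with the endomorphism $f^*\otimes g'^*$. Let $X'$ be the normalization of $X$ in this field. The resulting rational self-map of $X'$ lifts the morphism $f$, so it is a morphism by the functoriality of integral closure.
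\end{proof}

We write $\Alb(X)$ for the Albanese variety of a resolution of $X$. The following fact is well known (cf. \cite[Proposition 3.7]{LS21}).

\begin{lem}\label{lemalb}
If $f$ has a Zariski dense orbit and $\Alb(X)\neq0$, then $\Alb(X)$ with the induced endomorphism is a factor of $(X,f)$.
\end{lem}

\begin{proof}
The closure $W$ of the image of $X$ is mapped onto itself. Let $B$ be the identity component of its stabilizer. Then $W/B$ is a point or is of general type \cite[Theorem 10.9]{Uen75}, and it has a dominant self-map with a dense orbit. Dominant self-maps of varieties of general type have finite order, so $W/B$ is a point. As $W$ generates $\Alb(X)$, we get $W=\Alb(X)$.
\end{proof}

\subsection{Nef eigenclasses}
A \emph{nef eigenclass} is a non-zero nef class $A\in N^1(X)_\R$ such that $f^*A=aA$ for some $a>0$. The automorphism $f^*$ and its inverse preserve the nef cone. So the Perron-Frobenius theorem gives a nef eigenclass $D$ with eigenvalue $\la$. It also gives one whose eigenvalue is the smallest modulus of an eigenvalue of $f^*$. \textbf{We fix $D$ from now on.}

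We identify two Weil $\R$-divisors when they have the same intersection numbers with all products of $d-1$ classes of $N^1(X)_\R$. Write $W\preceq W'$ if $W'-W$ is non-negative on all products of $d-1$ nef classes, and set $\deg W:=(W\cdot H^{d-1})$. By the projection formula, $f^*$ is an automorphism of this space of Weil classes, and both $f^*$ and its inverse preserve $\preceq$.

Let $\pi:(X,f)\dashrightarrow (Y,g)$ be a factor and $L\in N^1(Y)_\R$. We define the Weil class $\pi^*L$ by pulling back to a resolution of $\pi$ and pushing forward to $X$. If $L$ is nef and non-zero, then $\deg\pi^*L>0$. Since $f$ is finite and $\pi$ is defined in codimension one, we have $f^*\pi^*L=\pi^*g^*L$.

\begin{lem}\label{lemcompare}
Let $M,N$ be Weil classes of positive degree with $f^*M=aM$ and $f^*N=bN$, where $a,b>0$. If $N\preceq cM$ for some $c>0$, then $a=b$.
\end{lem}

\begin{proof}
We have $b^n\deg N\leq c\,a^n\deg M$ for every $n\in\Z$.
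\end{proof}

\begin{lem}\label{lemsiu}
Let $Z$ be a smooth projective variety of dimension $d$. Let $A,N,L$ be nef classes on $Z$ with $L$ big, and let $s$ be the largest integer such that $(A^s\cdot L^{d-s})>0$. If $s<d$ and $(N\cdot A^s\cdot L^{d-s-1})=0$, then $cA-N$ is pseudo-effective for some $c>0$.
\end{lem}

\begin{proof}
As $L$ is big, $(N\cdot A^j\cdot L^{d-j-1})$ is at most a constant times $(A^j\cdot L^{d-j})$. So it vanishes for all $j\geq s$. Hence, as $\epsilon\to0$,
$$(N\cdot(A+\epsilon L)^{d-1})=O(\epsilon^{d-s}),\qquad ((A+\epsilon L)^d)\geq \epsilon^{d-s}(A^s\cdot L^{d-s}).$$
By Siu's inequality \cite[Theorem 2.2.15]{Laz04}, there is $c>0$ such that $c(A+\epsilon L)-N$ is big for all small $\epsilon>0$. Now let $\epsilon\to 0$.
\end{proof}

A curve $C$ is \emph{$A$-trivial} if $(A\cdot C)=0$. We say that $X$ is \emph{covered} by such curves if one of them passes through each point of a dense open subset.

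\begin{lem}\label{lemnefred}
Let $A$ be a nef eigenclass with eigenvalue $a$. If $X$ is covered by $A$-trivial curves, then $(X,f)$ has a fibration $(Y,g)$ with $\dim Y<d$ and $\la_1(g)\geq a$. In particular, if $X$ is covered by $D$-trivial curves, then $(X,f)$ has a reduction.
\end{lem}

\begin{proof}
Let $\pi:X\dashrightarrow Y$ be the nef reduction of $A$ (see \cite{BCE02}, and \cite{Leh14} for $\R$-divisors). Its general fiber is irreducible, $A$ is numerically trivial on it, and every $A$-trivial curve through a very general point is contracted by $\pi$. So $e:=\dim Y$ satisfies $0<e<d$.

Let $Z$ be the closure of a very general fiber. Since $f^*A=aA$, the class $A$ is numerically trivial on $f(Z)$. So $f(Z)$ is contracted by $\pi$, and $f^*\C(Y)\subseteq\C(Y)$. By Lemma \ref{lemchow}, we may assume that $Y$ carries an endomorphism $g$ which makes it a fibration.

Let $H_Y$ be ample on $Y$. On a resolution of $\pi$ we have $(A\cdot(\pi^*H_Y)^e\cdot H^{d-e-1})=0$. Lemma \ref{lemsiu} gives $A\preceq c\,\pi^*H_Y$. Hence
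$$a^n\deg A\leq c\deg\pi^*(g^n)^*H_Y$$
for all $n\geq0$, and $a\leq\la_1(g)$.
\end{proof}

\section{The ramification divisor}
Let $R$ be the ramification divisor of $f$. It is an effective Weil divisor, and $K_X\sim f^*K_X+R$. This section is devoted to the following trichotomy.

\begin{pro}\label{proram}
Assume that $\la>1$. Then one of the following holds:
\begin{itemize}
\item[(i)] an iterate of $f$ is polarized;
\item[(ii)] $(X,f)$ has a reduction;
\item[(iii)] there is a reduced divisor $E$, possibly empty, which contains the support of $R$ and satisfies $f^{-1}(E)=E$.
\end{itemize}
\end{pro}

\subsection{Small divisors}
Let $A$ be a nef eigenclass with eigenvalue $a$, and assume that $A$ is not big. Let $s<d$ be the largest integer such that $(A^s\cdot H^{d-s})>0$. Set
$$\gamma_A:=A^s\cdot H^{d-s-1}.$$

\begin{defi}
An effective Weil divisor $W$ is \emph{$A$-small} if $((f^n)^*W\cdot\gamma_A)\to0$ as $n\to\infty$. We denote by $F_A\subseteq\C(X)$ the set consisting of $0$ and of the functions whose polar divisor is $A$-small.
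\end{defi}

An effective divisor is $A$-small if and only if all its prime components are. The property is preserved by $f^*$ and by linear equivalence.

\begin{lem}\label{lemrsmall}
If $X$ is not covered by $A$-trivial curves, then $R$ is $A$-small.
\end{lem}

\begin{proof}
For $n\geq0$, consider the ample class $H_n:=(f^*)^{-n}H$ and set $\gamma:=A^s\cdot H_n^{d-s-1}$. We have $(A\cdot\gamma)=0$. We claim that $(K_X\cdot\gamma)\geq0$.

Assume that $(K_X\cdot\gamma)<0$, and set $c:=(H\cdot\gamma)/(-K_X\cdot\gamma)$. Fix a smooth point $x\in X$ and an integer $k\geq1$. Approximate the factors of $\gamma$ by ample $\Q$-divisors, and intersect general members of their large multiples which pass through $x$. We get a smooth curve $C\subseteq X_\reg$ through $x$ with
$$(K_X\cdot C)<0,\qquad ((H+kA)\cdot C)\leq (c+1)(-K_X\cdot C).$$
By the Miyaoka-Mori theorem \cite[II.5.8]{Kol96}, there is a rational curve $C_k$ through $x$ such that $((H+kA)\cdot C_k)\leq 2d(c+1)$. The curves $C_k$ have bounded degree, so they lie in finitely many numerical classes. Hence $(A\cdot C_k)=0$ for $k\gg0$. So $X$ is covered by $A$-trivial curves. This contradiction proves the claim.

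By the projection formula,
$$((f^n)^*K_X\cdot\gamma_A)=a^{-ns}(\deg f)^n(K_X\cdot\gamma)\geq0.$$
Since $K_X\sim(f^n)^*K_X+\sum_{i<n}(f^i)^*R$, we get
$$\sum_{i=0}^{n-1}((f^i)^*R\cdot\gamma_A)\leq(K_X\cdot\gamma_A)$$
for every $n$. The terms of this sum are non-negative, so they tend to $0$.
\end{proof}

\begin{lem}\label{lemfield}
The following holds.
\begin{itemize}
\item[(i)] $F_A$ is a field. It is algebraically closed in $\C(X)$, and $f^*F_A\subseteq F_A$.
\item[(ii)] Every factor $(Y,g)$ with $\C(Y)\subseteq F_A$ satisfies $\la_1(g)=a$.
\item[(iii)] If $R$ is $A$-small and Proposition \ref{proram}{\rm (iii)} fails, then $F_A\neq\C$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The poles of a sum or a product are among the poles of its terms. The zero divisor of a function is linearly equivalent to its polar divisor. So $F_A$ is a field, and it is clearly stable under $f^*$. If $u$ is algebraic over $F_A$, there is $v\in F_A\setminus\{0\}$ such that $uv$ is integral over a ring $\C[u_1,\dots,u_k]$ with $u_i\in F_A$. The poles of $uv$ are among those of the $u_i$, so $u\in F_A$.

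(ii) Let $\pi:X\dashrightarrow Y$ be the factor map, and let $H_Y$ be very ample on $Y$. The ratio of two general sections of $H_Y$ gives an element of $F_A$ whose polar divisor has class $\pi^*H_Y$. Let $D_Y$ be a nef eigenclass of $g$ with eigenvalue $b:=\la_1(g)\geq1$, and set $N:=\pi^*D_Y$. As $0\preceq N\preceq c\,\pi^*H_Y$ for some $c>0$, we get
$$b^n(N\cdot\gamma_A)=((f^n)^*N\cdot\gamma_A)\to0.$$
So $(N\cdot\gamma_A)=0$. Lemma \ref{lemsiu}, applied on a resolution of $\pi$, gives $N\preceq c'A$. Then $b=a$ by Lemma \ref{lemcompare}.

(iii) Let $E$ be the union of the supports of the divisors $(f^n)^*R$, $n\geq0$. Then $f^{-1}(E)\subseteq E$. If $E$ had finitely many components, counting them would give $f^{-1}(E)=E$. So it has infinitely many components, and all of them are $A$-small.

Descend $(X,f)$ to a finitely generated field $K$. By the theorem of the base and the Lang-N\'eron theorem, the Weil divisor class group of $X_K$ is finitely generated (cf. \cite{Kah06}). The set $E$ contains infinitely many prime divisors of $X_K$. So some non-zero divisor supported on $E$ is principal, and it is the divisor of a non-constant element of $F_A$.
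\end{proof}

\subsection{Proof of Proposition \ref{proram}}
First assume that $D$ is big. The following argument is that of \cite{MZ18}. The map $\la^{-1}f^*$ is an automorphism of the pseudo-effective cone which fixes an interior point. So it generates a relatively compact group. Averaging an ample class over the closure of this group, we get an ample eigenclass with eigenvalue $\la$. Then $\la^d=\deg f$ is an integer. The corresponding eigenspace of $(f^d)^*$ is rational and meets the ample cone, so $f^d$ is polarized.

Now assume that $D$ is not big, and that (ii) and (iii) fail. By Lemma \ref{lemnefred}, $X$ is not covered by $D$-trivial curves. By Lemmas \ref{lemrsmall} and \ref{lemfield}, we have $F_D\neq\C$. By Lemmas \ref{lemchow} and \ref{lemfield}, $F_D$ is the function field of a leading fibration. There is no reduction, so $F_D=\C(X)$. This has two consequences:
\begin{equation}\label{equall}
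\text{every factor of $(X,f)$ is leading, and $H$ is $D$-small.}
\end{equation}

Let $\beta$ be the smallest modulus of an eigenvalue of $f^*$ on $N^1(X)_\R$. If $\beta>1$, then $(f^n)^*H-H$ is ample for $n\gg0$. This is impossible, because $H$ is $D$-small and $(H\cdot\gamma_D)>0$. So $\beta\leq1<\la$.

Let $B$ be a nef eigenclass with eigenvalue $\beta$. It is not big, since otherwise $D\preceq cB$, contrary to Lemma \ref{lemcompare}. If $X$ were covered by $B$-trivial curves, Lemma \ref{lemnefred} and (\ref{equall}) would give a reduction. So Lemmas \ref{lemrsmall} and \ref{lemfield} apply to $B$. With Lemma \ref{lemchow}, they give a factor $(Y,g)$ with $\la_1(g)=\beta$. This contradicts (\ref{equall}). \qed

\section{The fundamental group}
We now treat case (iii) of Proposition \ref{proram}.

\begin{defi}
An \emph{equivariant group} for $(X,f)$ is a connected commutative algebraic group $\sG$ of positive dimension which acts faithfully on $X$, together with an isogeny $\psi:\sG\to\sG$ such that $f\circ\sigma=\psi(\sigma)\circ f$ for every $\sigma\in\sG$.
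\end{defi}

\begin{pro}\label{progroup}
Assume that $f$ has a Zariski dense orbit, that $\deg f>1$, and that Proposition \ref{proram}{\rm (iii)} holds. Then a cover of an iterate of $(X,f)$ has an equivariant group.
\end{pro}

If $R=0$, we take $E=\emptyset$. After replacing $f$ by an iterate, we have $f^*E_i=q_iE_i$ for every component $E_i$ of $E$. If $R\neq0$, some $q_i$ is larger than $1$. Set
$$U:=X_\reg\setminus E,\qquad U^\circ:=f^{-1}(U).$$
By the purity of the branch locus, $f:U^\circ\to U$ is finite \'etale. Hence $U^\circ\subseteq U$, and $U\setminus U^\circ$ has codimension at least two. So $\pi_1(U^\circ)=\pi_1(U)$. After the choice of a base point and of a path to its image, $f$ induces an injective endomorphism $\phi$ of $\pi_1(U)$ whose image has index $\deg f$.

Let $G$ be the profinite completion of $\pi_1(U)$. It is topologically finitely generated, and $\phi$ extends to an injective endomorphism of $G$ with open image.

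\subsection{Linear representations}
Let $\overline U$ be a smooth compactification of $U$ with simple normal crossing boundary $\partial$. A \emph{Bogomolov sheaf} is a saturated rank one subsheaf of some $\Omega^k_{\overline U}(\log\partial)$, $k\geq1$, whose Iitaka dimension takes the largest possible value, namely $k$. The variety $U$ is \emph{special} if there is no such sheaf. Otherwise there is a unique one for which $k$ is maximal, and it defines the core fibration of $U$ \cite[Sections 9 and 10]{Cam11}. The invariance of the core was used in the compact case in \cite{AC08}.

\begin{lem}\label{lemspecial}
The variety $U$ is special. Consequently, every representation $\pi_1(U)\to{\rm GL}_n(\C)$ has virtually nilpotent image.
\end{lem}

\begin{proof}
The second assertion follows from the first by \cite[Theorem E]{CDY22}. Assume that $U$ is not special. Let $\sL\subseteq\Omega^k_{\overline U}(\log\partial)$ be the Bogomolov sheaf with $k$ maximal.

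The morphism $f:U^\circ\to U$ pulls back logarithmic tensors of $U$ to logarithmic tensors of $U^\circ$. The latter are logarithmic tensors of $U$, because $U\setminus U^\circ$ has codimension at least two. So the saturation of $f^*\sL$ is a Bogomolov sheaf, and it equals $\sL$ by uniqueness. Thus $f^*$ is a linear automorphism of $W:=H^0(\overline U,\sL^m)$ for every $m\geq1$.

For $m$ large and divisible, $W$ defines a rational map with irreducible general fibers onto a projective variety $S$ of dimension $k$. The map $f$ induces a projective linear automorphism $g$ of $S$. The elements of $W$ are pull-backs of rational $m$-canonical forms on $S$. These forms have at most logarithmic poles along every divisor over $S$, since their pull-backs are logarithmic.

The space of these forms is stable under $g^*$. So there are a $g$-equivariant resolution $\wt S$ and a $g$-invariant simple normal crossing divisor $\Theta$ which contains all their poles. Then $W\subseteq H^0(\wt S,m(K_{\wt S}+\Theta))$, and $\wt S\setminus\Theta$ is of log general type. Its automorphism group is finite \cite[Theorem 11.12]{Iit82}. So $g$ has finite order, which contradicts the existence of a dense orbit.
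\end{proof}

\subsection{The contraction group}
We identify a unipotent algebraic group over $\Q_p$ with its group of $\Q_p$-points. Roots exist and are unique in such a group. The next lemma holds for any topologically finitely generated profinite group $G$ and any continuous injective endomorphism $\phi$ with open image. Set
$$C:=\{x\in G\mid\phi^n(x)\to1\},\qquad G_+:=\bigcap_{n\geq0}\phi^n(G).$$

\begin{lem}\label{lemcontraction}
The set $C$ is a closed normal subgroup, $G=C\rtimes G_+$, and $\phi$ restricts to an automorphism of $G_+$. For every prime $p$ there are a unipotent group $\sN_p$ over $\Q_p$ and a continuous homomorphism $\rho_p:G\to\sN_p\rtimes\Aut(\sN_p)$ with the following properties:
\begin{itemize}
\item[(i)] $\rho_p(C)\subseteq\sN_p$ and $\rho_p(G_+)\subseteq\Aut(\sN_p)$;
\item[(ii)] there is a closed normal subgroup $P$ of $G$ such that $P\subseteq C$, $\phi(P)\subseteq P$, and $\rho_p$ maps $P$ isomorphically onto an open subgroup of $\sN_p$;
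\item[(iii)] $\rho_p$ is injective on every torsion-free pro-$p$ subgroup of $C$.
\end{itemize}
If all the groups $\sN_p$ are trivial, then $C$ has finite exponent.
\end{lem}

\begin{proof}
The first sentence is Reid's theorem \cite{Rei14}. It shows that $\phi(C)$ is open in $C$. So the direct limit of $C$ under $\phi$ is a totally disconnected locally compact group with a contractive automorphism, and it contains $C$ as an open subgroup. By \cite[Theorems A and B]{GW10}, it is a direct product $T\times\prod_p\sN_p$. Here $T$ has finite exponent $r$, each $\sN_p$ is a unipotent group over $\Q_p$, and almost all $\sN_p$ are trivial. Let ${\rm pr}:C\to\sN_p$ be the projection.

The closed subgroup of $C$ generated by the $r$-th powers is compact and open in $\prod_\ell\sN_\ell$. So it is the product of its Sylow subgroups. Let $P$ be its Sylow $p$-subgroup. It is open in $\sN_p$, and it is stable under all continuous endomorphisms of $C$.

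For $x\in G$, conjugation by $x$ on $P$ extends uniquely to an algebraic automorphism $\Ad(x)$ of $\sN_p$. For $c\in C$ we have ${\rm pr}(xcx^{-1})=\Ad(x){\rm pr}(c)$, because both sides have the same $r$-th power. Now set $\rho_p(cx):=({\rm pr}(c),\Ad(x))$ for $c\in C$ and $x\in G_+$. The stated properties follow from the product decomposition.
\end{proof}

We return to the group $G$ attached to $U$.

\begin{lem}\label{lemnontorsion}
There is a prime $p$ such that $\sN_p\neq1$.
\end{lem}

We postpone the proof to the end of this section.

\begin{proof}[Proof of Proposition \ref{progroup}]
Fix $p$ as in Lemma \ref{lemnontorsion}, and write $\rho:=\rho_p$. Its target is a linear group over $\Q_p$, and $\Q_p$ embeds in $\C$. So $\rho(G)$ has an open nilpotent subgroup, by Lemma \ref{lemspecial} and continuity.

Let $G'$ be the intersection of all open subgroups of $G$ of index at most $k$. It is open, and $\phi(G')\subseteq G'$. We take $k$ so large that $\rho(G')$ is nilpotent. Set $P':=P\cap G'$, and let $Z$ be the intersection of $P'$ with the center of $G'$.

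\medskip

We first show that $Z$ is infinite and that $\phi(Z)\subseteq Z$. The non-trivial normal subgroup $\rho(P')$ of the nilpotent group $\rho(G')$ meets its center non-trivially. Since $P'$ is normal in $G'$ and $\rho$ is injective on $P'$, we get $Z\neq1$. As $Z$ is torsion-free, it is infinite.

Let $x\in G'$. Some iterate of the commutator map $y\mapsto[x,y]$ is trivial on $P'$. Differentiating at $1$, we see that $\Ad(x)$ is unipotent on the Lie algebra of $\sN_p$. For $z\in Z$, the element $\phi(z)\in P'$ commutes with the finite index subgroup $\phi(G')$ of $G'$. So a power of $\Ad(x)$ fixes $\log\phi(z)$. By unipotence, $\Ad(x)$ itself fixes it. Hence $\phi(z)\in Z$.

\medskip

Let $U'\to U$ be the finite \'etale cover attached to $G'$, and let $X'$ be the normalization of $X$ in $\C(U')$. Since $\phi(G')\subseteq G'$, the map $f$ lifts to an endomorphism $f'$ of $X'$ which induces $\phi|_{G'}$. For $n\geq0$, the map $f'^n$ is a connected finite \'etale covering over $U'$, with fiber $G'/\phi^n(G')$.

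An element $z\in Z$ acts on this fiber and commutes with the monodromy. So it defines a deck transformation of $f'^n$. By normalization, this extends to an automorphism $\sigma_{n,z}$ of $X'$. We have
\begin{equation}\label{equdeck}
f'\circ\sigma_{n+1,z}=\sigma_{n,z}\circ f',\qquad\sigma_{n+1,\phi(z)}=\sigma_{n,z}.
\end{equation}
The first identity holds because $f'$ is a morphism from the covering $f'^{n+1}$ to the covering $f'^n$, and so it commutes with the monodromy. For the second, note that a lift of a loop $\ell$ through $f'^n$ is a lift of $f'\circ\ell$ through $f'^{n+1}$. So its two sides are deck transformations of $f'^{n+1}$ which agree at a point.

By (\ref{equdeck}), the finite groups
$$\sD_n:=\{\sigma_{n,z}\mid z\in Z\}\simeq Z/(Z\cap\phi^n(G'))$$
form an increasing sequence. Their union $\sD$ is infinite, because $Z$ is infinite and $Z\cap G_+=1$. Also by (\ref{equdeck}), there is a surjective endomorphism $\psi$ of $\sD$ such that $f'\circ\sigma=\psi(\sigma)\circ f'$.

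\medskip

Let $\sD'\subseteq\sD$ be the subgroup which acts trivially on $N^1(X')$. It has finite index, because torsion subgroups of ${\rm GL}_n(\Z)$ are finite. As $f'^*$ is bijective on $N^1(X')_\R$, we have $\psi(\sD')=\sD'$. The automorphisms of $X'$ which fix an ample class form an algebraic group \cite{Bri18}. Let $\overline{\sD'}$ be the Zariski closure of $\sD'$ in this group. It is commutative and has positive dimension. The closed subgroup
$$\{(\sigma,\tau)\in\overline{\sD'}\times\overline{\sD'}\mid f'\circ\sigma=\tau\circ f'\}$$
surjects onto both factors, and its first projection is injective. So it is the graph of a surjective endomorphism of $\overline{\sD'}$. The identity component of $\overline{\sD'}$ is then an equivariant group for $(X',f')$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemnontorsion}]
First assume that $q:=q_i>1$ for some $i$, and let $p$ be a prime factor of $q$. Let $\ell\in G$ be the class of a small loop around $E_i$. Then $\phi(\ell)$ is conjugate to $\ell^q$. The monodromy of $\ell$ on the covering $f^n$ has cycles of length $q^n$. So the Sylow $p$-subgroup of $\overline{\langle\ell\rangle}$ is isomorphic to $\Z_p$.

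Let $\ell_+$ be the projection of $\ell$ to $G_+$. In the quotient of $G_+$ by any open characteristic subgroup, $\phi$ is an automorphism. So $\ell_+$ and $\ell_+^q$ have the same order there, and this order is prime to $p$. Hence our copy of $\Z_p$ lies in $C$. By Lemma \ref{lemcontraction}(iii), $\sN_p\neq1$.

\medskip

Now assume that $R=0$, so that $U=X_\reg$. Let $\Lambda:=m\,{\rm NS}(X)\subseteq H^2(X,\Z)$, where $m\geq1$ kills the torsion of ${\rm NS}(X)$. It is an $f^*$-stable lattice. The map $\Lambda_\Q\to H^2(U,\Q)$ is injective. Indeed, on a resolution which is an isomorphism over $U$, a class in its kernel becomes a combination of exceptional divisors, and such a class is zero by the negativity lemma.

The map $f^*$ multiplies the intersection form on $\Lambda$ by $\deg f>1$. So it is not surjective on $\Lambda$, as one sees by taking the greatest common divisor of the values of this form. Let $p$ be a prime factor of $\det(f^*|_\Lambda)$.

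Consider the compact torus $T:={\rm Hom}(\Lambda,S^1)$ and the topological principal $T$-bundle on $X$ whose Chern class is the inclusion $\Lambda\subseteq H^2(X,\Z)$. Let $\wt U$ be its restriction to $U$. The map $f$ lifts to a continuous self-map of this bundle which is equivariant for the isogeny $\theta:T\to T$ dual to $f^*|_\Lambda$. Over $U$, this lift is a finite covering.

As before, we get an injective endomorphism with open image of the profinite completion $\wt G$ of $\pi_1(\wt U)$, and we may assume that it lifts $\phi$. Denote by $\wt C$, $\wt G_+$, $\wt\sN_p$ and $\wt\rho_p$ the objects given by Lemma \ref{lemcontraction}. The kernel of $\wt G\to G$ is the closure of the image of $\pi_1(T)=\Lambda^\vee$, and it is central.

Let $M\subseteq\Lambda^\vee\otimes\Z_p$ be the direct summand on which $\theta$ is topologically nilpotent. It is non-zero by the choice of $p$, and it maps into $\wt C$. The fiber of the $n$-th iterated covering contains a copy of $\Lambda^\vee/\theta^n\Lambda^\vee$, on which $\Lambda^\vee$ acts by translations. So $M$ injects into $\wt C$. By Lemma \ref{lemcontraction}(iii), $\wt\rho_p$ is injective on $M$.

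Suppose that the lemma is false. Then $C$ has finite exponent $r$, so $c^r$ is central in $\wt G$ for every $c\in\wt C$. By the uniqueness of roots, $\wt\rho_p(\wt C)$ is central in $\wt\rho_p(\wt G)$. Since $\wt\rho_p(\wt C)$ is open in $\wt\sN_p$, the group $\wt\sN_p$ is commutative and $\wt\rho_p(\wt G_+)=1$. Thus $\wt\rho_p$ is a homomorphism to a $\Q_p$-vector space which is non-zero on $\Lambda^\vee$. So the first map in the exact sequence
$$H^1(\wt U,\Q_p)\longrightarrow H^1(T,\Q_p)=\Lambda\otimes\Q_p\longrightarrow H^2(U,\Q_p)$$
is non-zero. But the second map is injective, which is a contradiction.
\end{proof}

\section{Equivariant groups}\label{secgroup}

\begin{pro}\label{proaction}
Assume that $f$ has a Zariski dense orbit, that $\la>1$, and that $(X,f)$ has an equivariant group. Then an iterate of $(X,f)$ has a reduction, or a leading factor which is polarized or is an abelian variety.
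\end{pro}

\begin{proof}
If $d=1$, then $f$ is polarized. So assume that $d\geq2$ and that no iterate has a reduction. By Lemma \ref{lemnefred}, $X$ is not covered by $D$-trivial curves.

Let $(\sG,\psi)$ be the equivariant group. The maximal connected affine subgroup of $\sG$ is the product of a vector group and a torus, and both are stable under $\psi$.

\medskip

\emph{The vector group is trivial.} Otherwise it contains an eigenline $\G_a$ of $\psi$. The closures $C_x$ of the general $\G_a$-orbits have the same numerical class, and $f$ maps $C_x$ birationally onto $C_{f(x)}$. So $\la(D\cdot C_x)=(D\cdot C_x)$. Hence the curves $C_x$ are $D$-trivial, which is impossible.

\medskip

\emph{The case where the torus is trivial.} Now $\sG$ is an abelian variety. Let $o_x:\sG\to X$ be the orbit map of $x$. The class $L:=o_x^*D$ does not depend on $x$, and it is non-zero because $X$ is not covered by $D$-trivial curves. Since $f\circ o_x=o_{f(x)}\circ\psi$, we have $\psi^*L=\la L$. So $\la_1(\psi)\geq\la$.

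By the Nishi-Matsumura theorem (cf. \cite{Bri10}), the homomorphism $\sG\to\Alb(X)$ induced by the action has finite kernel. It intertwines $\psi$ with the linear part of the endomorphism induced by $f$. So that endomorphism has first dynamical degree at least $\la$. By Lemma \ref{lemalb}, $\Alb(X)$ is a leading factor.

\medskip

\emph{The case where the torus $T$ is non-trivial.} The general $T$-orbit is free. The normalization of its closure is a complete toric variety whose fan does not depend on the orbit. Indeed, it is the normal fan of the weight polytope of a linearized very ample line bundle. The map $f$ induces a finite toric self-map of this variety which extends $\psi|_T$. So $\psi$ permutes the rays of the fan.

After replacing $f$ by an iterate, we therefore get a subgroup $\G_m\subseteq T$ on which $\psi(\sigma)=\sigma^q$ for an integer $q\geq1$. For the closure $C_x$ of a general $\G_m$-orbit, we have $f_*C_x=qC_{f(x)}$ and $(D\cdot C_x)\neq0$. So $q=\la$.

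Apply Lemma \ref{lemchow} to the field $\C(X)^{\G_m}$. We get a fibration $(Y,g)$ of dimension $d-1$ and an equidimensional morphism $\pi:\wt X\to Y$. Since this is not a reduction, $\la_1(g)<q$. Choose a non-zero $t\in\C(X)$ of weight one for $\G_m$. Then $f^*t$ has weight $q$, so
$$f^*t=s\,t^q\qquad\text{for some }s\in\C(Y)^*.$$

Let $\Gamma\subseteq Y$ be a prime divisor. For a prime divisor $V\subseteq\wt X$ which dominates $\Gamma$, let $m_V$ be its multiplicity in the pull-back of $\Gamma$, and set $v(V):=\ord_V(t)/m_V$. Define a Weil $\Q$-divisor on $Y$ by
$$\Delta:=\sum_\Gamma\Big(\min_{\pi(V)=\Gamma}v(V)\Big)\Gamma.$$
Set $V':=\wt f(V)$. Let $r$ and $e$ be the ramification indices of $\wt f$ along $V$ and of $g$ along $\Gamma$. Then
$$r\,m_{V'}=e\,m_V,\qquad r\,\ord_{V'}(t)=q\,\ord_V(t)+m_V\,\ord_\Gamma(s).$$
Hence $e\,v(V')=q\,v(V)+\ord_\Gamma(s)$. Since $\wt f$ maps fibers onto fibers, every prime divisor which dominates $g(\Gamma)$ is the image of one which dominates $\Gamma$. Taking minima, we get
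\begin{equation}\label{equdelta}
g^*\Delta=q\Delta+\dv(s).
\end{equation}

\begin{lem}\label{lemprincipal}
There are $m\geq1$ and $u\in\C(Y)^*$ such that $m\Delta=\dv(u)$.
\end{lem}

Set $t':=t^m/u$. It has weight $m$, so it is not constant. The quotient $f^*t'/t'^q=s^mu^q/g^*u$ lies in $\C(Y)$, and its divisor on $Y$ is zero by (\ref{equdelta}). So $f^*t'=c\,t'^q$ for some $c\in\C^*$. Thus $t'$ defines a polarized leading factor $(\PP^1,z\mapsto cz^q)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemprincipal}]
After replacing $\Delta$ by a multiple, we may assume that $g^*\Delta\sim q\Delta$ and that $\Delta=W_1-W_2$ with $W_1,W_2$ effective and integral. Choose an effective Cartier divisor $H_Y\geq W_1+W_2$.

Let $\tau:\wt Y\to Y$ be a resolution. A Weil divisor $W$ on $Y$ has a class $[W]$ in the quotient of $N^1(\wt Y)_\R$ by the span of the exceptional divisors. The strict transform of $(g^n)^*W_i$ is effective and is bounded above by $\tau^*(g^n)^*H_Y$. Hence
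$$q^n\|[\Delta]\|=\|[(g^n)^*\Delta]\|=O(\|(g^n)^*H_Y\|)=o(q^n).$$
So $[\Delta]=0$.

After taking a further multiple, $\Delta$ is linearly equivalent to the push-forward of some $L\in\Pic^0(\wt Y)=\Pic^0(\Alb(Y))$. The push-forward is injective on this group, since a numerically trivial exceptional divisor is zero. So the endomorphism $g_0$ of $\Alb(Y)$ induced by $g$ satisfies $g_0^*L=qL$.

If $L$ is not torsion, then $g_0^*$ acts as multiplication by $q$ on a non-zero abelian subvariety of $\Pic^0(\Alb(Y))$. Dually, the linear part of $g_0$ acts as multiplication by $q$ on a non-zero quotient of $\Alb(Y)$. With Lemma \ref{lemalb}, this gives $\la_1(g)\geq\la_1(g_0)\geq q^2$, a contradiction. So $L$ is torsion.
\end{proof}

\section{Leading factors and arithmetic degrees}

\subsection{Leading factors}

\begin{proof}[Proof of Theorem \ref{thmfactorintro}]
First let the base field be $\C$. We argue by induction on $d$. If $\deg f=1$, then $f$ is finite and birational, so it is an automorphism and there is nothing to prove. Assume that $\deg f>1$.

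We may replace $(X,f)$ by an iterate or by a cover. By Propositions \ref{proram}, \ref{progroup} and \ref{proaction}, we may then assume that $(X,f)$ has a leading factor of type (a) or (b), or that it has a reduction $(Y,g)$. In the first case we are done.

In the second case, $g$ has a dense orbit, $\la_1(g)>1$ and $\dim Y<d$. By induction, a cover $Y'$ of an iterate of $(Y,g)$ has a leading factor of type (a), (b) or (c). This factor has dimension less than $d$. By Lemma \ref{lembasechange}, $Y'$ is a leading factor of a cover of an iterate of $(X,f)$. This completes the induction.

Now let $(X,f)$ be defined over $\Qb$. A dense orbit remains dense over $\C$. The cover and the factor obtained over $\C$ are defined over a finitely generated $\Qb$-algebra, and we specialize them at a general closed point. This gives a cover and a factor over $\Qb$, of the same dimension and of the same type. The number $\la_1(g)$ does not change, because the intersection numbers which define it are constant in flat families.
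\end{proof}

\subsection{Arithmetic degrees}
We work over $\Qb$.

\begin{lem}\label{lemheight}
If KSC holds for a leading factor of a cover of an iterate of $(X,f)$, then it holds for $(X,f)$.
\end{lem}

\begin{proof}
Let $x$ have a dense orbit. Its orbit under $f^m$ is also dense, and we have $\alpha_{f^m}(x)=\alpha_f(x)^m$ and $\la_1(f^m)=\la_1(f)^m$. A point above $x$ in a cover has a dense orbit and the same arithmetic degree, since ample divisors pull back to ample divisors. So we may assume that $(X,f)$ itself has a leading factor $\pi:X\dashrightarrow Y$ for which KSC holds.

After moving $x$ along its orbit, we may assume that $\pi$ is defined at $x$. Set $y:=\pi(x)$. Let $S$ be the set of those $n$ for which $\pi$ is defined at $f^n(x)$. The points $f^n(x)$, $n\in S$, are dense in $X$, and $\pi(f^n(x))=g^n(y)$ for $n\in S$. So the orbit of $y$ is dense. On the domain of $\pi$, ample heights satisfy $h_Y\circ\pi\leq c\,h_X$ for some $c>0$. As both arithmetic degrees exist as limits, we get
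$$\la_1(f)=\la_1(g)=\alpha_g(y)\leq\alpha_f(x)\leq\la_1(f).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmkscintro}]
We may replace $X$ by its normalization. Assume that KSC fails for $f$. Then $f$ has a dense orbit and $\la_1(f)>1$. Let $(Y,g)$ be given by Theorem \ref{thmfactorintro}. By Lemma \ref{lemheight}, KSC fails for $g$. It holds for polarized endomorphisms \cite{CS93} (see \cite[Lemma 2.3]{NZ10} for the passage from numerical to linear equivalence) and for abelian varieties \cite{KS16b,Sil17}. So $g$ is an automorphism.

Then $\la_1(f)^m=\la_1(g)$ is an eigenvalue of an automorphism of the lattice $N^1(Y)$. Hence $\la_1(f)$ is an algebraic unit. This proves (i).

An equivariant resolution $\wt Y$ of $Y$ is a leading factor of $(Y,g)$, through the inverse of the resolution map. So KSC fails on $\wt Y$ by Lemma \ref{lemheight}. If $\deg f>1$, then $\dim\wt Y<d$. This proves (ii), and the last assertion follows in the same way.
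\end{proof}

\begin{proof}[Proof of Corollary \ref{corkscintro}]
Case (ii) follows from Theorem \ref{thmkscintro}(ii), since KSC holds for automorphisms of surfaces \cite{Kaw08} and is trivial for automorphisms of curves.

For (iii), assume that KSC fails, and keep the notation of the previous proof. The exponents of $g$ are the numbers $\mu_i(f)^m$, $i\in I$, for a subset $I$ which we may take to contain $1$. Their product is $\deg g=1$. There is a point $y$ with dense orbit such that $1\leq\alpha_g(y)<\la_1(g)$. By \cite[Theorem 1.1]{SXY25}, $\alpha_g(y)$ is one of these exponents. So $I$ has the properties excluded in (iii).

Finally, such a set $I$ contains an index $i$ with $\mu_i(f)<1$. So (i) is a special case of (iii).
\end{proof}

\end{document}
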